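\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}

\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cind}{\operatorname{c-ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\ch}[1]{\langle #1\rangle}
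\newcommand{\step}[1]{\par\medskip\textit{Step #1.}}

\begin{document}

\title{Admissibility and pro-$p$-Iwahori invariants for all reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a nonarchimedean local field $F$ of residual characteristic $p$, with no restriction on $G$, $F$ or $p$. We prove that three conditions are equivalent: every smooth irreducible mod $p$ representation of $G$ is admissible; the functor of pro-$p$-Iwahori invariants is an equivalence on the representations generated by their invariants; every isotropic simple factor of the adjoint group is $\PGL_2$ over $F=\Qp$. In particular, $\GL_n(\Qp)$ has irreducible non-admissible representations for all $n\geq 3$ and all $p$. This completes results of Ghate--Le--Sheth, Le--Singh, Huang, and Kozio\l.
\end{abstract}

\maketitle

\section{Introduction}

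Let $F$ be a nonarchimedean local field of residual characteristic $p$, let $G$ be the group of $F$-points of a connected reductive group $\bG$, and let $k$ be a field of characteristic $p$. Choose a pro-$p$-Iwahori subgroup $I_1$, with Hecke algebra $\cH$ over $k$. Every nonzero smooth $k$-representation of $G$ has nonzero $I_1$-invariants, and it is admissible exactly when these are finite-dimensional. Writing $\mathfrak{Rep}^{I_1}_k(G)$ for the category of smooth representations generated by their $I_1$-invariants, we have a functor
\begin{equation}\label{functor}
\mathfrak{Rep}^{I_1}_k(G)\longrightarrow \mathfrak{Mod}\text{-}\cH,\qquad \pi\longmapsto \pi^{I_1},
\end{equation}
with left adjoint $M\mapsto M\otimes_{\cH}\cind_{I_1}^G k$.

This functor is an equivalence for $\GL_2(\Qp)$ and $\SL_2(\Qp)$ \cite{Oll,Koz16,OS}, and the irreducible representations of these groups are admissible. Irreducible non-admissible representations were first found by Le \cite{Le} and Ghate--Sheth \cite{GS}, for $\GL_2$ over unramified extensions of $\Qp$. They are now known for $\GL_n(F)$ when $p>3$ and the residue field is not $\Fp$ \cite{GLS}, and when $p>7$ and $F\neq\Qp$ \cite{LS}. They are also known for $\GL_2(F)$ when $p=7$ and $F\neq \Qp$ \cite{LS}, and when $p\geq5$ and $F\ne\Qp$ is totally ramified over $\Qp$ \cite{Hua}. Kozio\l\ \cite{Koz26} passed to all split groups other than tori, under the hypotheses just quoted for $\GL_n$, and deduced that \eqref{functor} is then not an equivalence. All of these constructions start from a diagram for $\GL_2(F)$, so none applies when $F=\Qp$.

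In this paper we settle both questions for all groups. Call $\bG$ \emph{small} if every isotropic $F$-simple factor of its adjoint group is $\PGL_2$ over $F=\Qp$. For $F\neq\Qp$, this means that $\bG$ is anisotropic modulo its center.

\begin{thm*}[Theorems \ref{thm:nonadm} and \ref{thm:equiv}]
For any $F$, $\bG$ and $k$ as above, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item Every smooth irreducible $k$-representation of $G$ is admissible.
\item The functor \eqref{functor} is an equivalence of categories.
\item $\bG$ is small.
\end{enumerate}
If they fail, $G$ has at least $2^{\aleph_0}$ isomorphism classes of smooth irreducible non-admissible $k$-representations.
\end{thm*}

The new cases include $\GL_n(\Qp)$ for $n\geq3$, $\mathrm{Sp}_4(\Qp)$, $G_2(\Qp)$, non-split groups, and the small primes.

We use no diagrams. After a reduction to relative rank at most two, we find a finitely generated representation $Y$ having $Y\oplus Y$ as a subquotient (Proposition \ref{prop:double}). Some quotient of $Y$ then contains infinitely many independent copies of $Y$. This leaves room to impose relations which no admissible representation can satisfy, and Zorn's lemma finishes the proof. The last step is inspired by the construction of maximal subgroups of infinite index by Margulis--Soifer \cite{MS}. It is not explicit, and unlike \cite{GLS,LS} it gives no control of endomorphism algebras.

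The subquotients are detected by a variant of Emerton's derived ordinary parts \cite{Em}, closely related to Heyer's functor \cite{Hey}. We compute it on principal series by the method of Hauseux \cite{Hau}. Lemmas \ref{lem:X} and \ref{lem:embed} are versions of the comparison between compact and parabolic induction in \cite{Her,HV,Abe}. Related phenomena appear in the non-admissibility of universal supersingular representations \cite{Wu,FLLMR}, and in Grosse-Kl\"onne's observation \cite{GK} that his exactness criterion fails for the Steinberg weight of $\PGL_3(\Qp)$.

\section{Notation and recollections}\label{sec:notation}

All representations are smooth, and $\varpi$ is a uniformizer of $F$. Bold letters denote algebraic groups and italic letters their groups of points. Fix a maximal split torus $\mathbf S$ with centralizer $\mathbf Z$ and Weyl group $W_0$, and opposite minimal parabolic subgroups $B=ZN$ and $B^-=ZN^-$. Fix an alcove $C$ in the apartment of $\mathbf S$ and a special vertex $x_0$ of $C$. Let $I$ be the Iwahori subgroup of $C$ and $I_1$ its pro-$p$ radical. Put $Z_0=Z\cap I$, $Z_1=Z\cap I_1$ and $N_0=N\cap I_1$. Then $I_1=N_0Z_1(I_1\cap N^-)$, the groups $Z_0$ and $Z_1$ are normal in $N_G(\mathbf S)$, and $Z_0/Z_1$ is finite of order prime to $p$. We use the following results.

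\begin{itemize}[label=$\diamond$]
\item The subgroup $G^{\aff}$ generated by the parahoric subgroups is generated by $Z_0$, $N$ and $N^-$, and has finite index if $\bG$ is semisimple. It carries an affine Tits system, whose Weyl group is the semidirect product of $W_0$ and the free abelian group $(Z\cap G^{\aff})/Z_0$. See \cite[\S3]{Vig16}.
\item The algebra $\cH$ is a finite module over its center, which is a finitely generated $k$-algebra \cite{Vig14}. Hence simple $\cH$-modules are finite-dimensional.
\item For $G=\SL_2(\Qp)$, the functor \eqref{functor} is an equivalence for every $p$ (including $2$) and every $k$ \cite[Introduction and \S3]{OS}.
\item A torsion-free pro-$p$ $p$-adic Lie group of dimension $d$ is a Poincar\'e group of dimension $d$ \cite[I.4.5]{Ser}. With coefficients in $\Fp$, corestriction from an open subgroup in degree $i$ is dual to restriction in degree $d-i$.
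\item For a split reductive group over $\Fp$, an irreducible algebraic representation with $p$-restricted highest weight stays irreducible on the $\Fp$-points. Its invariants under the $\Fp$-points of the upper unipotent subgroup form the highest weight line. See \cite[\S2]{Her}.
\end{itemize}

\section{Generic ordinary parts}\label{sec:ord}

In this section the coefficient field is $\Fp$, and $\bG$ is adjoint, absolutely simple and isotropic. \emph{We write $G$ for $G^{\aff}$, and $Z$, $B$, $B^-$ for their intersections with $G^{\aff}$.} Thus $Z/Z_0$ is free abelian.

Fix $m\geq 1$ such that $\Lambda=\{\lambda(\varpi)^m:\lambda\in X_*(\mathbf S)\}$ lies in $G$. This group is central in $Z$, stable under $W_0$, and embeds in $Z/Z_0$ with finite index. Let $\Lambda^+$ be the monoid of those $\lambda$ with $\lambda N_0\lambda^{-1}\subset N_0$, and fix a regular $t\in\Lambda^+$. Put
\[
R^+=\Fp[\Lambda^+],\qquad R=\Fp[\Lambda],\qquad Q=\operatorname{Frac}(R).
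\]
By a \emph{module} we mean a smooth representation of $Z$ over $Q$ on which $\Lambda$ acts through $\Lambda\subset Q^\times$.

For a closed subgroup $N'\subset N$ and a representation $V$ of $N'$, let
\[
L^i_{N'}(V)=\varinjlim_{N''} H^i(N'',V),
\]
where $N''$ runs over the compact open subgroups of $N'$ and the transition maps are corestrictions. If $V$ is a representation of $B$, then $L^i(V):=L^i_N(V)$ is a smooth representation of $B/N=Z$, and we define the module
\[
E^i(V)=L^i(V)\otimes_RQ.
\]
The $E^i$ form a cohomological $\delta$-functor commuting with filtered colimits.

The ring $R^+$ acts on $V^{N_0}$ by the operators $h_\lambda=\sum_{n\in N_0/\lambda N_0\lambda^{-1}}n\lambda$. Since the groups $N^{(j)}=t^{-j}N_0t^j$ exhaust $N$, we have
\[
L^0(V)=V^{N_0}[h_t^{-1}],\qquad E^0(V)=V^{N_0}\otimes_{R^+}Q .
\]
For a representation $U$ of $Z$ and $u\in U$, let $f_u\in\Ind_{B^-}^GU$ be the function supported on $B^-N_0$ with value $u$ on $N_0$. Then $h_\lambda f_u=f_{\lambda u}$.

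\begin{lemma}\label{lem:mackey}
\begin{enumerate}[label=(\alph*)]
\item Let $J$ be $I_1$ or a parahoric subgroup containing $I$, and let $\sigma$ be a representation of $J$. Then
\[
L^i(\cind_J^G\sigma)\cong\bigoplus_{g}\cind_{Z\cap J}^Z H^i(N\cap gJg^{-1},\sigma^g),
\]
where $g\in N_G(\mathbf S)$ runs over representatives of $B\backslash G/J$.
\item Let $U$ be a representation of $Z$. The Bruhat filtration of $\Ind_{B^-}^GU$ by $B$-subrepresentations has graded pieces $\mathrm{gr}_w$, $w\in W_0$, with
\[
L^i(\mathrm{gr}_w)\cong U^w\otimes L^i_{N_w}(\Fp),\qquad N_w=N\cap w^{-1}N^-w,
\]
where $z$ acts on $U^w$ as $wzw^{-1}$. For $w\neq1$, the space $L^i_{N_w}(\Fp)$ is one-dimensional if $\operatorname{char}F=0$ and $i=\dim_{\Qp}N_w$, and is zero otherwise. In particular $u\mapsto f_u$ induces an isomorphism $U\cong L^0(\Ind_{B^-}^GU)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N'\subset N$ be closed and $V=\cind_{N'}^N\sigma$. The functions supported on $N'N^{(j)}$ form a subspace $V_j\cong\Ind_{N'\cap N^{(j)}}^{N^{(j)}}\sigma$, and $L^i(V)=\varinjlim_j H^i(N^{(j)},V_j)$. By Shapiro's lemma the $j$-th term is $H^i(N'\cap N^{(j)},\sigma)$. By the double coset formula the transition maps are corestrictions. So $L^i(V)=L^i_{N'}(\sigma)$. This gives (a) by the Mackey decomposition, and the first formula of (b) because $\mathrm{gr}_w=\cind_{ZN_w}^BU^w$.

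Let $w\neq1$, and let $N''\subset N_w$ be compact open. Suppose $\operatorname{char}F=p$. Then $N_w$ has a central subgroup isomorphic to $F$, so it has a central element $z\notin N''$ of order $p$. Restriction from $N''\times\langle z\rangle$ to $N''$ is surjective on cohomology, so corestriction is zero.

Suppose $\operatorname{char}F=0$, and put $d=\dim_{\Qp}N_w$. Corestriction is bijective in degree $d$. In degree $i<d$, corestriction from $N''$ to $t^{-j}N''t^j$ is dual, up to conjugation, to restriction from $N''$ to $t^jN''t^{-j}$ in degree $d-i>0$. The latter vanishes for large $j$, since $H^{d-i}(N'',\Fp)$ is finite.
\end{proof}

The letter $\psi$ will always denote a finite-dimensional representation of $Z_0/Z_1$. Put
\[
U_\psi=\cind_{Z_0}^Z\psi,\qquad E_\psi=U_\psi\otimes_RQ,\qquad \Pi_\psi=\Ind_{B^-}^GU_\psi,
\]
and let $A_\psi\subset\Pi_\psi$ be the subrepresentation generated by the $f_u$ with $u\in\psi$. These constructions are additive in $\psi$. The representation $A_\psi$ is finitely generated, and $U_\psi$ is $R$-free of finite rank. Each $c\in R$ acts on $U_\psi$, and so defines a $G$-endomorphism $[c]$ of $\Pi_\psi$. We call a subrepresentation $W\subset\Pi_\psi$ \emph{full} if $E^0(W)$ is all of $E^0(\Pi_\psi)=E_\psi$. For example, $A_\psi$ is full.

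\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=(\alph*)]
\item If $\psi$ is irreducible then $E_\psi$ is simple. Every simple module has this form.
\item For a representation $V$ of $G$, we have $E^0(V)^{Z_1}=V^{I_1}\otimes_{R^+}Q$.
\item $A_\psi$ is stable under $[c]$ for $c\in R^+$, and $\Pi_\psi=\bigcup_n[t]^{-n}A_\psi$. Every full subrepresentation contains $[c]A_\psi$ for some nonzero $c\in R^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The algebra $\End_Z(U_\psi)$ is graded by a subgroup of the free abelian group $Z/Z_0$, and its nonzero homogeneous elements are invertible. So it is a domain. It is finite over $R$, so $\End(E_\psi)$ is a division algebra. The restriction of $E_\psi$ to $Z_0$ is a sum of conjugates of $\psi$. Hence a nonzero submodule contains $\psi$, therefore contains the image of a nonzero endomorphism, and so is everything. Any simple module has nonzero $Z_1$-invariants, so it is a quotient of some $E_\psi$.

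(b) If $v$ is fixed by $Z_1N_0$ and $n$ is large, then $t^nv$ is fixed by $I_1\cap t^nI_1t^{-n}$, and $h_t^nv$ is its trace to $I_1$. In the same way, $V^{I_1}$ is stable under $R^+$. If $v\in V^{N_0}$ has $Z_1$-invariant image in $E^0(V)$, then some nonzero $c\in R^+$ kills the finitely many vectors $zv-v$, $z\in Z_1$. So $h_t^ncv\in V^{I_1}$ for large $n$.

(c) Stability follows from $[\lambda]f_u=h_\lambda f_u$. The union is therefore a subrepresentation containing $f_{\lambda u}$ for all $\lambda\in\Lambda$ and $u\in\psi$. For $z\in Z$, the function $zt^nf_{t^{-n}u}$ has value $zu$ on the arbitrarily small group $zt^nN_0t^{-n}z^{-1}$, and vanishes elsewhere on $N$. So the union contains all functions supported in $B^-N$, and these generate $\Pi_\psi$. Finally, if $W$ is full, some nonzero $c\in R^+$ carries the finitely many $f_u$, $u\in\psi$, into $W^{N_0}$. Then $[c]A_\psi\subset W$.
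\end{proof}

Let $X=\cind_{I_1}^G\Fp=\Fp[G/I_1]$, and let $\psi_{\reg}=\Fp[Z_0/Z_1]$. Both $L^0(X)$ and the coinvariants $X_{N^-}=\Fp[N^-\backslash G/I_1]$ are isomorphic to $U_{\psi_{\reg}}^{\oplus|W_0|}$.

\begin{lemma}\label{lem:X}
The natural map $X\to\Ind_{B^-}^G(X_{N^-})$ is injective, and $E^0(W)\neq0$ for every nonzero subrepresentation $W\subset X$.
\end{lemma}

\begin{proof}
The space $X^{I_1}$ is the Hecke algebra, with basis $T_y$ for $y\in N_G(\mathbf S)/Z_1$. The product $T_yT_{y'}$ equals $T_{yy'}$ if lengths add, and otherwise involves only elements of length less than $\ell(y)+\ell(y')$. Left multiplication preserves $W^{I_1}$, and $h_t$ acts as $T_t$.

Take $0\neq f=\sum a_yT_y\in W^{I_1}$, and let $w$ have maximal length subject to $a_w\neq0$. Let $\cC$ be the open Weyl chamber with apex $x_0$ containing $tx_0$. Choose $v\in N_G(\mathbf S)$ fixing $x_0$ with $wC\subset v\cC$, and put $y_n=t^nv^{-1}$ for $n\geq1$. No wall separates $C$ from two alcoves lying in opposite Weyl chambers at $x_0$. Since $y_n^{-1}C\subset-v\cC$, $y_nC\subset\cC$ and $t^{-1}C\subset-\cC$, we get
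\[
\ell(y_nw)=\ell(y_n)+\ell(w),\qquad \ell(y_{n+1})=\ell(t)+\ell(y_n).
\]
So $T_{y_n}f=h_t^{n-1}T_{y_1}f$ lies in $W$, and $T_{y_nw}$ occurs in it with maximal length and with coefficient $a_w$. Therefore $L^0(W)\neq0$. As $L^0(X)$ is $R$-free, $E^0(W)\neq0$.

Now take $n$ so large that $x=y_nw$ satisfies $I_1xI_1=N_0xI_1$. Suppose $N^-xI_1$ meets $I_1yI_1$, with $\ell(y)\le\ell(x)$. Applying to a minimal gallery the retraction of the building attached to $N^-$, we find $y\in xZ_0$, so $I_1yI_1=N_0yI_1$. Uniqueness of factorization in $N^-ZN$ and the Iwahori decomposition of $xI_1x^{-1}$ then show that $y\in xZ_1$ and that the intersection is $xI_1$. Thus the image of $T_{y_n}f$ in $X_{N^-}$ has coefficient $a_w\neq0$ at $N^-xI_1$. So $W$ is not contained in the kernel of the natural map, and this kernel is zero.
\end{proof}

\begin{lemma}\label{lem:embed}
\begin{enumerate}[label=(\alph*)]
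\item Every nonzero subrepresentation $W$ of $\Pi_\psi$ has $E^0(W)\neq0$. Hence a $G$-map out of a subrepresentation of $\Pi_\psi$ is injective as soon as it is injective on $E^0$.
\item Given an embedding $E_\psi\hookrightarrow E^0(V)$, there is an embedding $A_\psi\hookrightarrow V$ with the same image on $E^0$.
\item A subrepresentation $W\subset X$ with $E^0(W)\cong E_\psi$ is isomorphic to a full subrepresentation of $\Pi_\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\psi$ is irreducible. Let $\iota_0:\psi\to(\cind_I^G\psi)^{I_1}$ be the canonical map. By Lemma \ref{lem:X} we may regard $\cind_I^G\psi\subset X\subset\Ind_{B^-}^G(X_{N^-})$. By Lemma \ref{lem:mackey}(b), for large $n$ there is a $Z_0$-map $j:\psi\to X_{N^-}$ with $h_t^n\iota_0(u)=f_{j(u)}$. It is nonzero, since $h_t^n\iota_0(u)$ is a sum of terms supported on distinct cosets. Its extension $U_\psi\to X_{N^-}$ is injective, because $E_\psi$ is simple and both sides are $R$-free. Inducing, we obtain an embedding
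\begin{equation}\label{eq:AX}
A_\psi\hookrightarrow\cind_I^G\psi\subset X,\qquad f_u\mapsto h_t^n\iota_0(u).
\end{equation}

(a) A nonzero subrepresentation of a direct sum of two representations meets the first or embeds in the second. So we may assume $\psi$ irreducible. Then $W$ meets some $[t]^{-n}A_\psi\cong A_\psi$, and we apply \eqref{eq:AX} and Lemma \ref{lem:X}.

(b) Consider an irreducible summand $\psi'$ of $\psi$. By Lemma \ref{lem:basic}(b), a nonzero multiple of the given map $\psi'\to E^0(V)$ comes from a $Z_0$-map $\psi'\to V^{I_1}$. This defines a $G$-map $\cind_I^G\psi'\to V$, which we compose with \eqref{eq:AX}. On $E_{\psi'}$ the result induces the given map, up to a scalar in $Q^\times$. The sum of these maps is injective by (a).

(c) The module $X_{N^-}\otimes_RQ$ is semisimple, so it has a projection onto $E^0(W)\cong E_\psi$. A nonzero multiple of this projection maps $X_{N^-}$ into $U_\psi$. The resulting map $W\to\Pi_\psi$ is bijective on $E^0$, hence injective by Lemma \ref{lem:X}.
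\end{proof}

Suppose $\bG$ is split over $F=\Qp$. Then we write $T,T_0,T_1$ for $Z,Z_0,Z_1$, and take the roots in $N$ to be positive. The characters of $T_0/T_1=\mathbf T(\Fp)$ are indexed by the root lattice modulo $p-1$, and we write $\ch\mu$ for the character attached to $\mu$. As usual, $w\cdot\mu=w(\mu+\rho)-\rho$, where $\rho$ is half the sum of the positive roots.

\begin{lemma}\label{lem:full}
\begin{enumerate}[label=(\alph*)]
\item If $\bG$ has relative rank one and $N\not\cong\Qp$, then $E^1(\Pi_\psi)=0$. If $\bG$ is split over $\Qp$, then
\[
E^i(\Pi_{\ch\mu})\cong\bigoplus_{\ell(w)=i}E_{\ch{w\cdot\mu}}.
\]
\item If $W\subset\Pi_\psi$ is full, there are exact sequences
\[
0\to E^i(\Pi_\psi/W)\to E^{i+1}(W)\to E^{i+1}(\Pi_\psi)\to0\qquad(i\geq0).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The endomorphisms $[\lambda]$ preserve the Bruhat filtration. By Lemma \ref{lem:mackey}(b), $[\lambda]$ acts on $E^*(\mathrm{gr}_w)$ as the scalar $\varepsilon_w(\lambda)\,w^{-1}\lambda w\in Q$, for some character $\varepsilon_w:\Lambda\to\Fp^\times$. For $\lambda=t$ these scalars are distinct. So the connecting maps vanish and $E^i(\Pi_\psi)=\bigoplus_wE^i(\mathrm{gr}_w)$. In particular, $E^i(\Pi_\psi)$ is finite-dimensional over $Q$, and $[c]$ acts invertibly on it for every nonzero $c\in R$.

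Part (a) follows. In the split case, $T_0$ acts on the top cohomology of $N_w\cap\bG(\Zp)$ through minus the sum of the roots in $N_w$, which is $w^{-1}\rho-\rho$.

For (b) we must show that $E^i(W)\to E^i(\Pi_\psi)$ is onto for all $i$. By finite-dimensionality and Lemma \ref{lem:basic}(c), this holds with $[t]^{-n}A_\psi$ in place of $W$, for large $n$. For a suitable $c\ne 0$, the endomorphism $[ct^n]$ maps this subrepresentation into $W$, and it acts invertibly on $E^i(\Pi_\psi)$.
\end{proof}

We write $\psi\succ\psi'$ if $E_{\psi'}$ embeds in $E^0(\Pi_\psi/W)$ for some full $W\subset\Pi_\psi$. This relation is compatible with direct sums.

\begin{lemma}\label{lem:succ}
\begin{enumerate}[label=(\alph*)]
\item If $\psi\succ\psi'$, there is a full $W\subset A_\psi$ such that $A_{\psi'}$ embeds in $A_\psi/W$.
\item Let $W\subset\Pi_\psi$ be full and $V=\Pi_\psi/W$. Suppose that $E_{\psi_1}\subset E^0(V)$, that $E_{\psi_3}$ embeds in $E^0(V)/E_{\psi_1}$, and that $\psi_1\succ\psi_2$. Then $\psi\succ\psi_2\oplus\psi_3$. In particular, $\psi\succ\psi_1\oplus\psi_3$ and $\psi_1\succ\psi_2$ imply $\psi\succ\psi_2\oplus\psi_3$.
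\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:embed}(b), $A_{\psi'}\subset\Pi_\psi/W'$ for some full $W'$. Being finitely generated, it lies in the image of some $[t]^{-n}A_\psi$. Take $W=[t]^nW'\cap A_\psi$.

(b) Choose $A_{\psi_1}\subset V$ inducing the given copy of $E_{\psi_1}$. By (a), there is a full $W_1\subset A_{\psi_1}$ with $E_{\psi_2}\subset E^0(A_{\psi_1}/W_1)$. The module $E^0(V/W_1)$ contains both $E^0(A_{\psi_1}/W_1)$ and $E^0(V)/E^0(W_1)=E^0(V)/E_{\psi_1}$. The first maps to zero in $E^0(V/A_{\psi_1})$ and the second maps injectively, so their sum is direct.
\end{proof}

\section{Non-admissible representations}

We keep the conventions of Section \ref{sec:ord} until Theorem \ref{thm:nonadm}.

\begin{propn}\label{prop:double}
Suppose that $\bG$ has relative rank one and $N\not\cong\Qp$, or that $\bG$ is split over $F=\Qp$ of type $A_2$, $B_2$ or $G_2$. Then $\psi\succ\psi\oplus\psi$ for some $\psi\neq0$.
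\end{propn}

\begin{proof}
If $\sigma$ is an irreducible representation of a parahoric subgroup $J\supset I$, then $\sigma$ embeds in $\Ind_{I_1}^J\Fp$, so $\cind_J^G\sigma\subset X$. By Lemma \ref{lem:embed}(c), we may view $X$ and these representations as full subrepresentations of suitable $\Pi_\psi$. Their modules $E^i$ are given by Lemma \ref{lem:mackey}(a). Lemma \ref{lem:full}(b) shows that, for $W\subset\Pi_\psi$ full,
\begin{equation}\label{eq:crit}
E^1(\Pi_\psi)\oplus E_{\psi'}\text{ embeds in }E^1(W)\quad\Longrightarrow\quad\psi\succ\psi'.
\end{equation}
Here the left side is semisimple in all the cases considered.

\step{1} We treat relative rank one. Put $\psi=\psi_{\reg}^{\oplus2}$, so that $X$ is full in $\Pi_\psi$. By Lemma \ref{lem:full},
\[
E^0(\Pi_\psi/X)=E^1(X)=\bigoplus_{w\in W_0}\bigl(\cind_{Z_1}^Z\Hom(N\cap wI_1w^{-1},\Fp)\bigr)\otimes_RQ.
\]
Since $N\not\cong\Qp$, the pro-$p$ groups $N\cap wI_1w^{-1}$ are not procyclic, so each $\Hom$ space has dimension at least $2$. As $Z_1$ is pro-$p$, each contains a $Z_1$-stable plane which is an extension of $\Fp$ by $\Fp$. Therefore $E^0(\Pi_\psi/X)$ contains an extension of $E_\psi$ by $E_\psi$. This gives $\psi\succ\psi$, and then $\psi\succ\psi\oplus\psi$ by Lemma \ref{lem:succ}(b).

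\step{2} We fix notation for the split groups over $\Qp$. Let $\alpha,\beta$ be the simple roots, with $\alpha$ short, and let $u_\delta$ be the Chevalley root homomorphisms. Take $x_0$ as the origin of the apartment. The parahoric subgroup of a point $y$ meets $N$ in
\[
\prod_{\delta>0}u_\delta(p^{n_\delta}\Zp),\qquad n_\delta=\lceil-\delta(y)\rceil .
\]
Note that $n_\delta+n_\epsilon-n_{\delta+\epsilon}\in\{0,1\}$ whenever $\delta+\epsilon$ is a root. Let $\gamma$ be a positive root, and suppose that $in_\delta+jn_\epsilon>n_\gamma$ whenever $\gamma=i\delta+j\epsilon$ with $i,j\geq1$ and $\delta,\epsilon$ distinct positive roots. By the commutator formula, raising $n_\gamma$ by one then defines a normal subgroup of index $p$. This yields a $T_1$-invariant character of weight $\ch{-\gamma}$. Characters obtained from different roots are independent, and the simple roots always qualify.

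Let $K=\bG(\Zp)$, let $\St$ be the Steinberg representation of $\bG(\Fp)$, and put $W_{\St}=\cind_K^G\St$. Let $N_+$ be the kernel of $\mathbf N(\Zp)\to\mathbf N(\Fp)$. Since $\St$ is the regular representation of $\mathbf N(\Fp)$ on a $T_0$-fixed generator, $H^i(\mathbf N(\Zp),\St)=H^i(N_+,\Fp)$. So $W_{\St}$ is full in $\Pi_{\ch0}$. Moreover $H^1(N_+,\Fp)$ is the sum of the characters $\ch{-\gamma}$, one for each positive root $\gamma$.

\step{3} We treat type $G_2$. Here $X$ is full in $\Pi_\psi$ for $\psi=\psi_{\reg}^{\oplus12}$, and $E^1(\Pi_\psi)\cong E_{\psi_{\reg}}^{\oplus24}$. For $w\in W_0$, the group $N\cap wI_1w^{-1}$ is described as in Step 2 by a point $y\in wC$.

Let $\gamma=l\alpha+\beta$ with $l\in\{1,2,3\}$. The only way to write $\gamma=i\delta+j\epsilon$ as above is $\gamma=i\alpha+(\gamma-i\alpha)$, and $in_\alpha+n_{\gamma-i\alpha}\geq n_\alpha+n_{\gamma-\alpha}$. So $\gamma$ gives a character as soon as $d:=n_\alpha+n_{\gamma-\alpha}-n_\gamma$ equals $1$. Replacing $w$ by $-w\in W_0$ replaces each $n_\delta$ by $1-n_\delta$, and hence $d$ by $1-d$. Thus each of the three roots gives a character for six values of $w$.

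Counting the simple roots as well, $E^1(X)$ contains $24+18$ copies of $E_{\psi_{\reg}}$. By \eqref{eq:crit}, $\psi_{\reg}^{\oplus12}\succ\psi_{\reg}^{\oplus18}$. So $\psi_{\reg}^{\oplus24}\succ\psi_{\reg}^{\oplus24}\oplus\psi_{\reg}^{\oplus12}$, and Lemma \ref{lem:succ}(b) gives $\psi_{\reg}^{\oplus24}\succ\psi_{\reg}^{\oplus48}$.

\step{4} We treat type $B_2$. If $p=2$, then $\ch0$ is the only character, $E^1(W_{\St})\cong E_{\ch0}^{\oplus4}$ and $E^1(\Pi_{\ch0})\cong E_{\ch0}^{\oplus 2}$. So $\ch0\succ\ch0^{\oplus2}$.

Let $p$ be odd. Let $J$ be the parahoric subgroup of the non-special vertex $x$ of $C$. At $x$ the long roots take integer values and the short roots take values in $\frac12+\mathbb Z$. The reductive quotient of $J$ has roots $\pm\beta,\pm(2\alpha+\beta)$. For $1\leq r\leq p-1$, let $\sigma_r$ be its irreducible representation of highest weight $\mu_r=r(\alpha+\beta)$. On the two root subgroups $\SL_2$ this is $\Sym^r\boxtimes\Sym^r$. The set $B\backslash G/J$ has two elements. For each representative $g$, the vertex $gx$ and the representation $\sigma_r^g$ have the same description as $x$ and $\sigma_r$. Hence $W_r=\cind_J^G\sigma_r$ is full in $\Pi_{\ch{\mu_r}}^{\oplus2}$.

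At $gx$ we have $n_\alpha+n_\beta=n_{\alpha+\beta}$ and $n_\alpha+n_{\alpha+\beta}=n_{2\alpha+\beta}+1$. So the quotient of $N\cap gJg^{-1}$ by $u_{2\alpha+\beta}(p^{n_{2\alpha+\beta}+1}\Zp)$ is
\[
\Gamma_1\times(D\rtimes\Gamma_2),\qquad \Gamma_1\cong\mathbb Z/p,\quad D\cong\Zp^2,\quad\Gamma_2\cong\Zp .
\]
Here $\Gamma_1$ comes from the root $2\alpha+\beta$, $D$ from $\alpha$ and $\alpha+\beta$, and $\Gamma_2$ from $\beta$. The groups $\Gamma_1$ and $\Gamma_2$ act on the two factors $\sigma',\sigma''$ of $\sigma_r^g$, and $D$ acts trivially. By inflation and the K\"unneth formula, $H^1(N\cap gJg^{-1},\sigma_r^g)$ contains the $T_0$-stable direct sum
\[
\bigl(H^1(\Gamma_1,\sigma')\otimes\sigma''^{\,\Gamma_2}\bigr)\ \oplus\ \bigl(\sigma'^{\,\Gamma_1}\otimes H^1(\Gamma_2,\sigma'')\bigr)\ \oplus\ \bigl(\sigma'^{\,\Gamma_1}\otimes(\Hom(D,\Fp)\otimes\sigma'')^{\Gamma_2}\bigr).
\]
The three summands are as follows.
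\begin{itemize}[label=$\diamond$]
\item For $r\leq p-2$, the first is the character $\ch{\mu_r-(r+1)(2\alpha+\beta)}$. For $r=p-2$ this equals $\ch{\mu_r}$.
\item The second is the character $\ch{\mu_r-(r+1)\beta}=\ch{s_\beta\cdot\mu_r}$.
\item In the third, $T_1$ acts trivially, and $\Hom(D,\Fp)$ is the standard representation of $\Gamma_2$, with weights $-\alpha$ and $-\alpha-\beta$. The tensor product $\Sym^1\otimes\Sym^r$ contains the product of the highest weight vectors, and also a copy of $\Sym^{r-1}$. So the third summand contains $\ch{\mu_r-\alpha}\oplus\ch{\mu_r-\alpha-\beta}=\ch{s_\alpha\cdot\mu_r}\oplus\ch{\mu_{r-1}}$.
\end{itemize}
Put $\psi_r=\ch{\mu_r}^{\oplus2}$, so that $\psi_0=\psi_{p-1}$. By \eqref{eq:crit} and Lemma \ref{lem:full}(a),
\[
\psi_r\succ\psi_{r-1}\quad(1\leq r\leq p-1),\qquad\psi_{p-2}\succ\psi_{p-2}\oplus\psi_{p-3}.
\]
Going round the cycle gives $\psi_{p-3}\succ\psi_{p-2}$, and hence $\psi_{p-2}\succ\psi_{p-2}\oplus\psi_{p-2}$.

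\step{5} We treat type $A_2$. Put $\gamma=\alpha+\beta=\rho$ and $V=\Pi_{\ch0}/W_{\St}$. The weights of $H^1(N_+,\Fp)$ are $-\alpha,-\beta,-\gamma$. By Poincar\'e duality, those of $H^2(N_+,\Fp)$ are $-\gamma-\beta,-\gamma-\alpha,-\gamma$. In each list the first two are the $w\cdot0$ with $w$ of the corresponding length. Lemma \ref{lem:full} gives
\[
E^0(V)\cong E^1(V)\cong E_{\ch{-\gamma}}.
\]
So $A_{\ch{-\gamma}}$ embeds in $V$. By Lemma \ref{lem:basic}(c), so does every finitely generated full $W'\subset\Pi_{\ch{-\gamma}}$. For such a $W'$ we have an exact sequence
\begin{equation}\label{eq:A2}
E^0(V/W')\to E^1(W')\to E^1(V)\cong E_{\ch{-\gamma}}.
\end{equation}

If $p=2$, then $\ch0$ is the only character, and $\ch0\succ\ch0$. Take $W'=W_{\St}$. Then $E^1(W')$ has length $3$, so $E^0(V/W')$ has length at least $2$. Lemma \ref{lem:succ}(b) gives $\ch0\succ\ch0^{\oplus2}$.

Let $p$ be odd, so that $\ch{-\gamma}\neq\ch0$. Let $\sigma$ be the irreducible representation of highest weight $\lambda=(p-2)\gamma$. Then $W'=\cind_K^G\sigma$ is full in $\Pi_{\ch{-\gamma}}$. Jantzen's sum formula \cite[II.8.19]{Jan} for $\lambda$ has the single term $\chi(0)$. So the dual Weyl module fits into an exact sequence
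\[
0\to\sigma\to H^0(\lambda)\to\Fp\to0.
\]
We claim that the connecting map $\Fp\to H^1(\mathbf N(\Zp),\sigma)$ is nonzero. If not, $H^0(\lambda)$ contains a nonzero vector $v$ fixed by $\mathbf N(\Fp)$ and $\mathbf T(\Fp)$. The weights occurring in $v$ lie in $p-1$ times the root lattice. Every nonzero element of this lattice is longer than $\lambda$, so $v$ has weight $0$. For $\delta>0$, the weight components of the identity $u_\delta(1)v=v$ show that $v$ is fixed by the algebraic root group of $\delta$. This is impossible, since $H^0(\lambda)^{\mathbf N}$ has weight $\lambda$.

Thus $E_{\ch0}$ is a composition factor of $E^1(W')$. Also $E^1(W')$ surjects onto $E^1(\Pi_{\ch{-\gamma}})$, which is $E_{\ch{-\gamma}}^{\oplus2}$ because $w\cdot(-\rho)=-\rho$. Every module is the direct sum of its eigenspaces under the Teichm\"uller lift of $\mathbf T(\Fp)$, so each of its composition factors also occurs as a submodule. Lemma \ref{lem:full}(b) now gives $\ch{-\gamma}\succ\ch0$, and \eqref{eq:A2} gives $\ch0\succ\ch0\oplus\ch{-\gamma}$. Hence $\ch0\succ\ch0^{\oplus2}$.
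\end{proof}

We next isolate the structure that produces non-admissible representations. A \emph{system} for a locally profinite group consists of a finitely generated $\Fp$-representation $Y$, an endomorphism $c$ of $Y$, a surjection $\theta:Y\to V$, and maps $\varphi_n:Y\to V$ for $n\geq1$. We require that $\theta c=0$, and that for every infinite set $\Sigma$ of positive integers the cokernel $V_\Sigma$ of
\[
\Phi_\Sigma=\bigl(\varphi_nc^n-\mathbf 1_\Sigma(n)\,\theta\bigr)_n:\ \bigoplus_{n\geq1}Y\longrightarrow V
\]
is nonzero.

\begin{lemma}\label{lem:system}
In the situation of Proposition \ref{prop:double}, the group $G^{\aff}$ has a system.
\end{lemma}

\begin{proof}
Let $\psi\succ\psi\oplus\psi$ with $\psi\neq 0$, and put $Y=A_\psi$. By Lemma \ref{lem:succ}(a), there is a full $W\subset Y$ such that $V_1=Y/W$ contains $Y_1\oplus Y_1'$, a sum of two copies of $Y$. Suppose $V_n$ contains a direct sum $Y_1\oplus\dots\oplus Y_n\oplus Y_n'$ of copies of $Y$. Let $V_{n+1}$ be the quotient of $V_n$ by the copy of $W$ in $Y_n'$. It contains $Y_1\oplus\dots\oplus Y_{n+1}\oplus Y_{n+1}'$. Put $V=\varinjlim V_n$. We obtain a surjection $\theta:Y\to V$ killing $W$, and an injection $(\varphi_n)_n:\bigoplus_nY\to V$.

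By Lemma \ref{lem:basic}(c), there is a nonzero $c_0\in R^+$ such that $c=[c_0]$ maps $Y$ into $W$. Then $\theta c=0$. Since $c$ is bijective on $E^0(Y)$, we get $E^0(\theta)=0$. So $E^0(\Phi_\Sigma)=E^0((\varphi_nc^n)_n)$, which is injective. By Lemma \ref{lem:embed}(a), applied to finite partial sums, $\Phi_\Sigma$ is injective. Its target is finitely generated and its source is not, so it is not surjective.
\end{proof}

We now return to an arbitrary connected reductive group $\bG$, with $G=\bG(F)$.

\begin{thm}\label{thm:nonadm}
Suppose $\bG$ is not small, and let $k$ be any field of characteristic $p$. Then $G$ has at least $2^{\aleph_0}$ isomorphism classes of smooth irreducible non-admissible $k$-representations.
\end{thm}

\begin{proof}
\step{1} We find a parabolic subgroup $\mathbf P$ with Levi factor $\mathbf M$, such that the adjoint group of $\mathbf M$ has a factor $\operatorname{Res}_{F'/F}\mathbf H$ with $\mathbf H$ over $F'$ as in Proposition \ref{prop:double}.

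Choose an isotropic simple factor of the adjoint group of $\bG$ which is not $\PGL_2$ over $\Qp$. Each of its simple relative roots defines a Levi subgroup of semisimple relative rank one. We are done unless $F=\Qp$ and the corresponding root groups are all one-dimensional. In that case the anisotropic part of the centralizer of a maximal split torus has no rational characters, so it acts trivially on these root groups and their opposites. They generate the factor, which is therefore split. Since it is not $\PGL_2$, it has two adjacent simple roots. These define a Levi subgroup of type $A_2$, $B_2$ or $G_2$.

\step{2} We construct a system for $G$. Put $H=\mathbf H(F')$, and take the system for $H^{\aff}$ given by Lemma \ref{lem:system}. Apply to it, in turn, compact induction to $H$, pullback along $M\to H$, and $\Ind_P^G$. These functors are exact, faithful, and commute with direct sums. So we need only check that $Y$ stays finitely generated.

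This is clear for compact induction. The image of $M$ contains the subgroup $H^+$ generated by the relative root groups of $H$. By Section \ref{sec:notation}, $H$ is the product of $H^+$ and a compact set, so a finitely generated smooth representation of $H$ is finitely generated over $H^+$. Finally, let $y_1,\dots,y_s$ generate $Y$ over $M$, and note that the center of $\mathbf M$ acts trivially on $Y$. Let $N'$ be the unipotent radical of the opposite parabolic subgroup, and $N'_0\subset N'$ a compact open subgroup. Central elements of $\mathbf M$ contract $N_0'$ arbitrarily. Hence the functions $\mathbf 1_{N_0'}\otimes y_i$ generate $C_c^\infty(N',Y)$ over $MN'$, and so generate $\Ind_P^GY$ over $G$.

\step{3} Extend the scalars of this system to $k$. For each infinite $\Sigma$, the representation $V_\Sigma$ is nonzero and finitely generated, so it has an irreducible quotient $\pi_\Sigma$. Let $q_\Sigma:V\to\pi_\Sigma$ be the projection. Then
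\begin{equation}\label{eq:rel}
q_\Sigma\theta\neq0,\qquad q_\Sigma\theta c=0,\qquad q_\Sigma\varphi_nc^n=\mathbf 1_\Sigma(n)\,q_\Sigma\theta .
\end{equation}
If $\pi_\Sigma$ were admissible, $\Hom_G(Y,\pi_\Sigma)$ would be finite-dimensional. The endomorphism $c$ acts on this space, and $q_\Sigma\theta$ lies in its kernel and in the image of all its powers. Fitting's lemma would give $q_\Sigma\theta=0$. So $\pi_\Sigma$ is not admissible.

\step{4} We count isomorphism classes. Fix an irreducible $\pi$, and regard $q_\Sigma$ as an element of $\Hom_G(V,\pi)$ whenever $\pi_\Sigma\cong\pi$. These elements are linearly independent. Indeed, take a shortest nontrivial relation $\sum a_jq_{\Sigma_j}=0$, and an integer $n$ lying in exactly one of $\Sigma_1,\Sigma_2$. Composing with $\varphi_nc^n$, and using \eqref{eq:rel} and the surjectivity of $\theta$, gives a shorter one. Now $\Hom_G(V,\pi)$ has countable dimension, since $\pi$ does and $V$ is finitely generated. So each isomorphism class accounts for only countably many of the $2^{\aleph_0}$ sets $\Sigma$.
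\end{proof}

\section{A criterion for equivalence}

The field $F$, the connected reductive group $\bG$, and the coefficient field $k$ of characteristic $p$ remain arbitrary.

\begin{thm}\label{thm:equiv}
The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item Every smooth irreducible $k$-representation of $G$ is admissible.
\item The functor \eqref{functor} is an equivalence of categories.
\item $\bG$ is small.
\end{enumerate}
\end{thm}

\begin{proof}
Put $X=k[G/I_1]$. Theorem \ref{thm:nonadm} shows that (i) implies (iii).

That (ii) implies (i) is the argument of \cite[Thm.~4.1]{Koz26}. Let $\pi$ be irreducible, and let $M\subset\pi^{I_1}$ be a nonzero submodule. Then $M\otimes_{\cH}X\to\pi$ is surjective. An equivalence preserves epimorphisms, so $M=\pi^{I_1}$. Thus $\pi^{I_1}$ is simple, and therefore finite-dimensional.

Assume (iii). The simply connected covers of the isotropic factors give commuting homomorphisms to $G$ from groups $G_1,\dots,G_n$, each equal to $\SL_2(\Qp)$; possibly $n=0$. Let $J_i\subset G_i$ be the pro-$p$-Iwahori subgroup determined by $C$, and put $J=J_1\times\dots\times J_n$. We suppress these homomorphisms from the notation. The Iwahori decomposition gives $I_1=JZ_1$. Hence $I_1wI_1=JwI_1$ for all $w\in N_G(\mathbf S)$, and so $X^J=X^{I_1}=\cH$.

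We claim that $X^{J_1\times\dots\times J_{i-1}}$ is generated over $G_i$ by its $J_i$-invariants. This space is spanned by the sums over the orbits of $J_1\times\dots\times J_{i-1}$ in $G/I_1$. Since $\prod G_j$ is transitive on alcoves, each orbit contains a coset $g_1\cdots g_n\omega I_1$ with $g_j\in G_j$ and $\omega$ normalizing $I_1$. The translate of this orbit by $g_i^{-1}$ is fixed by $J_i$, which proves the claim.

Let $M$ be an $\cH$-module. A free presentation of $M$ gives an exact sequence
\[
X^{(a)}\to X^{(b)}\to M\otimes_{\cH}X\to0 .
\]
Take invariants under $J_1,\dots,J_n$ in turn. At the $i$-th stage, the claim shows that we have a cokernel sequence in $\mathfrak{Rep}^{J_i}_k(G_i)$. The equivalence for $\SL_2(\Qp)$ shows that it stays exact on $J_i$-invariants. We conclude that the natural map $M\to(M\otimes_{\cH}X)^J$ is bijective. It factors through the $I_1$-invariants, so the unit $M\to(M\otimes_{\cH}X)^{I_1}$ is bijective.

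Now let $\pi\in\mathfrak{Rep}^{I_1}_k(G)$. The counit $\pi^{I_1}\otimes_{\cH}X\to\pi$ is surjective, and by the above it is bijective on $I_1$-invariants. Its kernel has no nonzero $I_1$-invariants, so it is zero. This proves (ii).
\end{proof}

\begin{cor}
Let $D$ be a finite-dimensional central division algebra over $F$, and let $n\geq2$. For $G=\GL_n(D)$, each of (i) and (ii) holds if and only if $n=2$ and $D=F=\Qp$. \qed
\end{cor}

\begin{thebibliography}{FLLMR}

\bibitem[Abe]{Abe} N.~Abe, \emph{A comparison between pro-$p$ Iwahori--Hecke modules and mod $p$ representations}, Algebra Number Theory \textbf{13} (2019).

\bibitem[Em]{Em} M.~Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I, II}, Ast\'erisque \textbf{331} (2010).

\bibitem[FLLMR]{FLLMR} Z.~Feng, H.~Lee, R.~Li, V.~McDonald, and N.~Reddy, \emph{Non-admissibility of some universal supersingular representations}, arXiv:2605.17836.

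\bibitem[GLS]{GLS} E.~Ghate, D.~Le, and M.~Sheth, \emph{Non-admissible irreducible representations of $p$-adic $\GL_n$ in characteristic $p$}, Represent. Theory \textbf{27} (2023).

\bibitem[GS]{GS} E.~Ghate and M.~Sheth, \emph{On non-admissible irreducible modulo $p$ representations of $\GL_2(\mathbb Q_{p^2})$}, C. R. Math. Acad. Sci. Paris \textbf{358} (2020).

\bibitem[GK]{GK} E.~Grosse-Kl\"onne, \emph{On the universal module of $p$-adic spherical Hecke algebras}, Amer. J. Math. \textbf{136} (2014).

\bibitem[Hau]{Hau} J.~Hauseux, \emph{Extensions entre s\'eries principales $p$-adiques et modulo $p$ de $G(F)$}, J. Inst. Math. Jussieu \textbf{15} (2016).

\bibitem[HV]{HV} G.~Henniart and M.-F.~Vign\'eras, \emph{Comparison of compact induction with parabolic induction}, Pacific J. Math. \textbf{260} (2012).

\bibitem[Her]{Her} F.~Herzig, \emph{The classification of irreducible admissible mod $p$ representations of a $p$-adic $\GL_n$}, Invent. Math. \textbf{186} (2011).

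\bibitem[Hey]{Hey} C.~Heyer, \emph{The left adjoint of derived parabolic induction}, arXiv:2204.11581.

\bibitem[Hua]{Hua} D.~Huang, \emph{Non-admissible smooth irreducible representations of $\GL_2(F)$ for totally ramified extensions $F/\Qp$}, arXiv:2611.06056.

\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Koz16]{Koz16} K.~Kozio\l, \emph{Pro-$p$-Iwahori invariants for $\SL_2$ and $L$-packets of Hecke modules}, Int. Math. Res. Not. (2016).

\bibitem[Koz26]{Koz26} K.~Kozio\l, \emph{Non-equivalence of pro-$p$-Iwahori invariants}, arXiv:2608.19570.

\bibitem[Le]{Le} D.~Le, \emph{On some nonadmissible smooth irreducible representations for $\GL_2$}, Math. Res. Lett. \textbf{26} (2019).

\bibitem[LS]{LS} D.~Le and M.~Singh, \emph{On the existence of nonadmissible irreducible smooth representations of $p$-adic $\GL_n$}, arXiv:2611.05552.

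\bibitem[MS]{MS} G.~A.~Margulis and G.~A.~Soifer, \emph{Maximal subgroups of infinite index in finitely generated linear groups}, J. Algebra \textbf{69} (1981).

\bibitem[Oll]{Oll} R.~Ollivier, \emph{Le foncteur des invariants sous l'action du pro-$p$-Iwahori de $\GL_2(F)$}, J. Reine Angew. Math. \textbf{635} (2009).

\bibitem[OS]{OS} R.~Ollivier and P.~Schneider, \emph{A canonical torsion theory for pro-$p$ Iwahori--Hecke modules}, Adv. Math. \textbf{327} (2018).

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Vig14]{Vig14} M.-F.~Vign\'eras, \emph{The pro-$p$-Iwahori--Hecke algebra of a reductive $p$-adic group, II}, M\"unster J. Math. \textbf{7} (2014).

\bibitem[Vig16]{Vig16} M.-F.~Vign\'eras, \emph{The pro-$p$-Iwahori Hecke algebra of a reductive $p$-adic group I}, Compos. Math. \textbf{152} (2016).

\bibitem[Wu]{Wu} Z.~Wu, \emph{A note on presentations of supersingular representations of $\GL_2(F)$}, arXiv:1911.12030.

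\end{thebibliography}

\end{document}
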